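\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Uniqueness in law for the stochastic wave equation]{On uniqueness in law for the stochastic wave equation with a degenerate noise coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_t^2u=\partial_x^2u+|u|^\alpha\dot W$ on the line, driven by space-time white noise. For every $0<\alpha<1$, we prove that uniqueness in law holds if and only if there is no interval on which the initial position and velocity both vanish. For arbitrary continuous data, including zero, there is exactly one law of a solution whose zero set has measure zero. It is the limit of nondegenerate approximations and depends continuously on the data. The results also cover coefficients which are not H\"older continuous of any order. The proof uses duality with a wave equation driven by jump noise, which may blow up.
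\end{abstract}
\maketitle

\section{Introduction and Main Results}

The simplest source of nonuniqueness for a stochastic differential equation (SDE) is a noise coefficient which vanishes at a point and is not Lipschitz there. In Girsanov's example \cite{gir62},
\[
dX=|X|^\alpha dB,\qquad 0<\alpha<1/2,
\]
the solution reaches $0$ and may then wait there, so uniqueness in law fails from every starting point. By the theory of Engelbert and Schmidt \cite{es85}, waiting is the only obstruction: the solution which spends no time at $0$ is unique in law.

Among stochastic partial differential equations, the best understood case is the heat equation $\partial_tu=\partial_x^2u+\sigma(u)\dot W$, where $\dot W$ is space-time white noise. Pathwise uniqueness holds if $\sigma$ is H\"older continuous of index greater than $3/4$ \cite{mp11} or equal to $3/4$ \cite{lxy26}. For $\sigma(u)=|u|^\alpha$ with $\alpha<3/4$, uniqueness in law fails from zero data \cite{mmp14}. Two further assumptions are known to give uniqueness in law below $3/4$. Mytnik \cite{myt98} proved it among \emph{nonnegative} solutions when $\sigma(u)=u^\alpha$ and $1/2<\alpha<1$. Han \cite{han26} proved it on the circle for H\"older coefficients which are \emph{bounded away from zero}.

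This paper concerns the stochastic wave equation
\begin{equation}\label{swe}
\begin{aligned}
\partial_t^2u&=\partial_x^2u+\sigma(u)\dot W,\qquad t>0,\ x\in\R,\\
u(0,x)&=u_0(x),\qquad \partial_tu(0,x)=u_1(x).
\end{aligned}
\end{equation}
Gomez, Lee, Mueller, Neuman and Salins \cite{glmns17} raised the uniqueness problem for \eqref{swe} and studied the model $\ddot X=|X|^\alpha\dot B$. They proved uniqueness for $\alpha>1/2$ when $(X_0,\dot X_0)\ne(0,0)$, and nonuniqueness from $(0,0)$ for $0<\alpha<1$. For the wave equation on an interval, Han \cite{han24} proved uniqueness in law when $\sigma$ is H\"older continuous of index greater than $3/4$ and bounded away from zero. Neither of the two assumptions above is available for \eqref{swe} with $\sigma(u)=|u|^\alpha$: the coefficient vanishes, and the equation does not preserve signs. We settle the question of uniqueness in law for this equation, for all $0<\alpha<1$ and all continuous data.

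Throughout, we assume that $\sigma\geq0$ has the form
\begin{equation}\label{H1}
\sigma(w)^2=\int(1-\cos\xi w)\,\nu(d\xi),
\end{equation}
where $\nu$ is a symmetric measure on $\R\setminus\{0\}$ with $\int(1\wedge\xi^2)\,\nu(d\xi)<\infty$, and that for some $c_0>0$ and $\alpha\in(0,1)$,
\begin{equation}\label{H2}
\sigma\text{ is nondecreasing on }[0,\infty),\qquad \sigma(w)\geq c_0w^\alpha\ \text{ for }0\leq w\leq1.
\end{equation}
The main example is $\sigma(w)=|w|^\alpha$, for which $\nu(d\xi)=c_\alpha|\xi|^{-1-2\alpha}d\xi$.

Let $\HH=[0,\infty)\times\R$. For $z=(t,x)\in\HH$, define the cone
\[
\Delta(z)=\{(s,y)\in\HH:\ |y-x|\leq t-s\}.
\]
We assume that $u_0$ and $u_1$ are nonrandom and continuous, and we write
\[
F(t,x)=\frac{u_0(x+t)+u_0(x-t)}2+\frac12\int_{x-t}^{x+t}u_1(y)\,dy.
\]
A \emph{weak solution} of \eqref{swe} is a continuous adapted random field $u$, on some filtered probability space carrying an $(\mathcal F_t)$-white noise $W$, such that
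\begin{equation}\label{mild}
u(z)=F(z)+\frac12\int_{\Delta(z)}\sigma(u)\,dW\qquad\text{a.s., for each }z\in\HH.
\end{equation}
The integral is that of Walsh \cite{wal86}. Laws are taken on $C(\HH)$, with the topology of locally uniform convergence.

Our main result gives the exact condition for uniqueness.

\begin{theorem}\label{t1}
Equation \eqref{swe} has a weak solution. It is unique in law if and only if there is no nonempty open interval on which $u_0$ and $u_1$ both vanish identically.
\end{theorem}

The next two theorems explain this condition by describing where a solution can vanish. Call a closed set $Z\subset\HH$ \emph{admissible} if $F=0$ on $Z$ and $\Delta(z)\subset Z$ for every $z\in Z$. The empty set is admissible.

\begin{theorem}\label{t2}
Let $u$ be a weak solution of \eqref{swe}, and let
\[
Z(u)=\{z\in\HH:\ u\equiv0\text{ on }\Delta(z)\}.
\]
Almost surely, $Z(u)$ is admissible and $u\neq0$ Lebesgue-a.e.\ outside $Z(u)$.
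\end{theorem}

\begin{theorem}\label{t3}
For every admissible set $Z$, there is a weak solution of \eqref{swe} such that, almost surely, $u=0$ on $Z$ and $u\ne0$ a.e.\ outside $Z$.
\end{theorem}

We call a weak solution \emph{nonvanishing} if, almost surely, $u\neq0$ a.e.\ on $\HH$. In this class the equation is well posed for all data, as in the theory of Engelbert and Schmidt. By a \emph{nondegenerate approximation} of $\sigma$ we mean a family $(\sigma_\eps)_{0<\eps\leq1}$ of continuous functions which converges locally uniformly to $\sigma$ as $\eps\to0$ and satisfies, for some constant $C_0$,
\begin{equation}\label{approx}
C_0^{-1}(\eps+\sigma^2)\leq\sigma_\eps^2\leq C_0(\eps+\sigma^2).
\end{equation}
For $\sigma(w)=|w|^\alpha$, one example is the Lipschitz family $|w|^\alpha\vee\sqrt\eps$.

\begin{theorem}\label{t4}
For all continuous data, \eqref{swe} has a nonvanishing solution, and its law is unique. This law depends continuously on $(u_0,u_1)$ under locally uniform convergence. For every nondegenerate approximation, it is the limit as $\eps\to0$ of the laws of any weak solutions with coefficients $\sigma_\eps$ and the same data.
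\end{theorem}

Finally, the nonvanishing solution from zero data describes the behavior at large times.

\begin{theorem}\label{t5}
Let $\sigma(w)=|w|^\alpha$ with $0<\alpha<1$, and put $\beta=1/(1-\alpha)$. Let $U$ be the nonvanishing solution with zero data. If $u$ is the nonvanishing solution with bounded data $u_0,u_1$, then $R^{-\beta}u(Rt,Rx)$ converges in law to $U(t,x)$ in $C(\HH)$ as $R\to\infty$. For all $p>0$ and $x\in\R$,
\[
\lim_{t\to\infty}t^{-p\beta}E|u(t,x)|^p=E|U(1,0)|^p\in(0,\infty).
\]
\end{theorem}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item There is no critical H\"older index in Theorem \ref{t1}. Conditions \eqref{H1} and \eqref{H2} hold for every even continuous $\sigma\geq0$ such that $\sigma(0)=0$, $\sigma\not\equiv0$, and $\sigma^2$ is concave on $[0,\infty)$. Indeed, as in P\'olya's criterion, $\sigma^2$ is then a mixture of the functions $|w|\wedge s$, $0<s\leq\infty$, each of which has the form \eqref{H1}. So $\sigma$ may behave like $1/\log(1/|w|)$ near $0$.

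\item The use of approximating dual processes comes from Mytnik \cite{myt98}, who worked with Laplace functionals of nonnegative solutions. We use characteristic functionals. For $\sigma(w)=|w|^\alpha$, the dual is formally
\[
\partial_t^2\psi=\partial_x^2\psi+|\psi|^{1/\alpha}\dot L,
\]
with $L$ a symmetric $2\alpha$-stable noise. This equation is superlinear, and its blowup is what allows nonuniqueness. The two themes of \cite{glmns17} are thus dual to each other. The key step is to show that, for a nonvanishing solution, the dual paths which blow up contribute nothing. For this we freeze the coefficient over a short time, as Fournier and Printems did in \cite{fp10}.

\item Theorem \ref{t2} is a unique continuation property. For such properties of linear stochastic wave equations, see \cite{ll26}. Upper bounds for moments under sublinear coefficients were obtained by Chen and Xia \cite{cx23}.

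\item We do not address pathwise uniqueness. We also do not know whether a nonempty set $Z$ in Theorem \ref{t3} always determines the law of the solution.
\end{enumerate}

\paragraph{\textbf{Structure of the paper.}} Theorems \ref{t2} and \ref{t3} are proved in Sections \ref{sec2} and \ref{sec3}. Section \ref{sec4} contains the duality argument and the proof of Theorem \ref{t4}. Theorems \ref{t1} and \ref{t5} are deduced in Section \ref{sec5}.

\section{Proof of Theorem \ref{t2}}\label{sec2}

By \eqref{H1}, $\sqrt2\,\sigma(w)$ is the norm of $e^{i\xi w}-1$ in $L^2(\nu)$. Hence $\sigma$ is even, continuous and subadditive, and so has at most linear growth. By \eqref{H2}, it vanishes only at $0$. We begin with some standard facts which are used throughout the paper. We write $\|\cdot\|_p$ for the norm in $L^p(P)$.

\begin{lemma}\label{l-std}
Fix a Borel set $G\subset\HH$ and $L<\infty$. Consider \eqref{mild} with $\sigma(u)$ replaced by $\one_Gg(u)$, where $g$ is continuous and $|g(w)|\leq L(1+|w|)$.
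\begin{enumerate}
\item[(a)] For each cone $D$ and $p\geq2$, every weak solution satisfies
\[
\|u(z)\|_p\leq C,\qquad\|(u-F)(z)-(u-F)(z')\|_p\leq C|z-z'|^{1/2}
\]
for $z,z'\in D$, where $C$ depends only on $D$, $p$, $L$ and $\sup_D|F|$.
\item[(b)] Suppose $g_k\to g$ and $F_k\to F$ locally uniformly, with the same $G$ and $L$. Then any corresponding weak solutions $u_k$ are tight, and every limit point is the law of a weak solution for $(g,F)$.
\item[(c)] A weak solution exists.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_N$ be the first time that $|u|$ reaches or exceeds $N$ in $D$, and let $f(t)$ be the supremum of $E[|u(t,x)|^p;\,t<\tau_N]$ over $x$ with $(t,x)\in D$. The Burkholder--Davis--Gundy (BDG) inequality gives $f(t)\leq C+C\int_0^tf(s)\,ds$. Gronwall's lemma and $N\to\infty$ give the first bound in (a). The second follows from BDG, since the symmetric difference of $\Delta(z)$ and $\Delta(z')$ has area at most $C|z-z'|$.

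By (a) and Kolmogorov's criterion, the pairs $(u_k,W_k)$ are tight, where $W_k$ is viewed as a Brownian sheet. In a limit $(u,W)$, the increments of $W$ after time $t$ are independent of $(u,W)$ up to time $t$. In the stochastic integral, replace $g_k(u_k)$ by its values at the lower left corners of a fine grid, and $\one_{G\cap\Delta(z)}$ by a nearby step function. By (a), the error is small in $L^2(P)$ uniformly in $k$. The resulting finite sums pass to the limit, which proves (b). For (c), apply (b) to Lipschitz approximations of $g$, for which solutions exist by Picard iteration in each cone \cite{wal86}.
\end{proof}

For a solution as in Lemma \ref{l-std}, we always write
\[
M(dz)=\one_Gg(u)\,W(dz),\qquad\mu(dz)=\one_Gg(u)^2\,dz.
\]

Now let $u$ be a weak solution of \eqref{swe}. The set $Z(u)$ is closed and contains the cone of each of its points. Almost surely, for all rational $z'$, $\mu(\Delta(z'))=0$ implies $M(\Delta(z'))=0$. By \eqref{mild} and continuity, $F=0$ on $Z(u)$. So $Z(u)$ is admissible.

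To prove the second assertion, we show that the quadratic variation of $u$ along characteristics does not charge the zero set. Fix a compact $K\subset\HH$, and let $Q=dz\times P$ on $K\times\Omega$. Let $e=(1,1)$. For $0<\ell\leq1$ and $z=(t,x)\in K$, set
\begin{gather*}
S_\ell(z)=\Delta(z+\ell e)\setminus\Delta(z),\\
Y_\ell(z)=\ell^{-1/2}M(S_\ell(z)),\qquad q_\ell(z)=\ell^{-1}\mu(S_\ell(z)).
\end{gather*}
The set $S_\ell(z)$ is a strip along the right edge of $\Delta(z)$, contained in $\{(s,y):t+x<s+y\leq t+x+2\ell\}$. By Lemma \ref{l-std}, all moments of $Y_\ell(z)$ and $q_\ell(z)$ are bounded uniformly in $\ell$ and $z$. By continuity of $u$, as $\ell\to0$,
\[
q_\ell(z)\to q(z):=2\int_0^t\sigma\big(u(s,x+t-s)\big)^2ds,
\]
pointwise and in $L^2(Q)$.

Both $Y_\ell(z)$ and, by It\^o's formula, $Y_\ell(z)^2-q_\ell(z)$ are stochastic integrals over $S_\ell(z)$. Hence the values of each at $z$ and $z'=(t',x')$ are orthogonal in $L^2(P)$ when $|t+x-t'-x'|>2\ell$. So if $b_\ell$ are uniformly bounded nonrandom functions on $K$, the integrals of $b_\ell Y_\ell$ and $b_\ell(Y_\ell^2-q_\ell)$ over any Borel subset of $K$ have second moments $O(\ell)$. Indicators of product sets span a dense subspace of $L^2(Q)$, and therefore
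\begin{equation}\label{weak}
b_\ell Y_\ell\to0\quad\text{and}\quad b_\ell(Y_\ell^2-q_\ell)\to0\qquad\text{weakly in }L^2(Q).
\end{equation}

By \eqref{mild}, there is a nonrandom function $c_\ell$ such that
\[
Y_\ell(z)-c_\ell(z)=2\ell^{-1/2}\big(u(z+\ell e)-u(z)\big).
\]
Let $\mathcal N=\{(z,\omega):u(z)=0\}$, and let $\mathcal N_\ell$ be the part of $\mathcal N$ where $u(z+\ell e)\neq0$. Then $Y_\ell=c_\ell$ on $\mathcal N\setminus\mathcal N_\ell$. Continuity of translations in $L^1$, applied for each $\omega$, gives $Q(\mathcal N_\ell)\to0$. Fix $R>0$ and take $b_\ell=\one_{\{|c_\ell|\leq R\}}$. By the Cauchy--Schwarz inequality,
\[
\int_{\mathcal N}b_\ell(Y_\ell-c_\ell)^2\,dQ\leq\int_{\mathcal N_\ell}(|Y_\ell|+R)^2\,dQ\to0.
\]
Since $q_\ell\leq(Y_\ell-c_\ell)^2-(Y_\ell^2-q_\ell)+2c_\ell Y_\ell$, it follows from \eqref{weak}, applied to $b_\ell$ and $b_\ell c_\ell$, that $\int_{\mathcal N}b_\ell q_\ell\,dQ\to0$. Also,
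\[
\int_{\mathcal N}(1-b_\ell)q_\ell\,dQ\leq\int_{\mathcal N_\ell}q_\ell\,dQ+\int_{\{|Y_\ell|>R\}}q_\ell\,dQ\leq o(1)+\frac CR.
\]
Letting $\ell\to0$ and then $R\to\infty$, we get $\int_{\mathcal N}q\,dQ=0$. The same argument applies with $e=(1,-1)$.

Thus, for almost every $\omega$, there is a Lebesgue null set $E_\omega$ with the following property: if $z\notin E_\omega$ and $u(z)=0$, then $u$ vanishes on both slanted edges of $\Delta(z)$. By Fubini's theorem, for almost every $z$ we have $z\notin E_\omega$, and the right edge of $\Delta(z)$ meets $E_\omega$ in a set of zero length. Suppose $u(z)=0$ at such a point. Then $u(z')=0$ for every $z'$ on that edge, and for almost every such $z'$ the function $u$ vanishes on the left edge of $\Delta(z')$. These left edges are dense in $\Delta(z)$, so $z\in Z(u)$. This proves Theorem \ref{t2}.\qed

\section{Proof of Theorem \ref{t3}}\label{sec3}

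By Lemma \ref{l-std}, it is enough to prove the following statement.

\begin{proposition}\label{p-limit}
Let $Z$ be admissible and let $(\sigma_\eps)$ be a nondegenerate approximation. Let $u_\eps$ be a weak solution of \eqref{mild} with coefficient $\one_{Z^c}\sigma_\eps$. Then every limit in law $u$ of $u_\eps$, along a sequence $\eps\to0$, is a weak solution of \eqref{swe}. Almost surely, $u=0$ on $Z$ and $u\neq0$ a.e.\ outside $Z$.
\end{proposition}

\begin{proof}
Since $Z$ is admissible, $u_\eps=0$ on $Z$. So $u=0$ on $Z$ and $\one_{Z^c}\sigma(u)=\sigma(u)$. By Lemma \ref{l-std}(b), $u$ solves \eqref{swe}. By Theorem \ref{t2} and Fubini's theorem, it remains to show that
\begin{equation}\label{goal}
P(z_0\in Z(u))=0\qquad\text{for each }z_0=(T,x_0)\notin Z\text{ with }T>0.
\end{equation}
This follows from Theorem \ref{t2} unless $F=0$ on $\Delta(z_0)$, which we now assume. By translation we may take $x_0=0$. Write $D_t=\Delta(t,0)$. Since $Z$ is closed, we can choose $T_*\in(0,T)$ such that $D_{T_*}\setminus Z$ has area $\kappa>0$. Let $\mu_\eps$ be the measure $\mu$ associated with $u_\eps$. By \eqref{approx},
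\begin{equation}\label{seed}
\mu_\eps(D_{T_*})\geq\eps\kappa/C_0.
\end{equation}

The next lemma says that a small amount of noise in one cone produces more noise in a slightly larger cone. Its proof is given at the end of this section.

\begin{lemma}\label{l-grow}
Let $\delta=(1-\alpha)/12$. There are $\theta_0>0$ and $C<\infty$, independent of $\eps$, such that if $0<\theta\leq\theta_0$, $T_*\leq t'<t\leq T$ and $t-t'\geq\theta^\delta$, then
\[
P\big(\mu_\eps(D_{t'})\geq\theta^2,\ \mu_\eps(D_t)<4\theta^2\big)\leq C\theta^\delta.
\]
\end{lemma}

Let $t_k=T_*+(T-T_*)/k$ for $k\geq1$. By \eqref{seed}, $\mu_\eps(D_{t_k})\geq4^{-k}$ for all large $k$. So if $\mu_\eps(D_T)<4^{-j}$, there is $k>j$ such that $\mu_\eps(D_{t_k})\geq4^{-k}$ and $\mu_\eps(D_{t_{k-1}})<4^{-(k-1)}$. For large $k$ we have $t_{k-1}-t_k\geq2^{-k\delta}$. Hence Lemma \ref{l-grow} gives, for all large $j$ and all $\eps$,
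\[
P\big(\mu_\eps(D_T)<4^{-j}\big)\leq C\sum_{k>j}2^{-k\delta}.
\]
Along our sequence, $\mu_\eps(D_T)$ converges in law to $\int_{D_T}\sigma(u)^2dz$, which therefore satisfies the same bound. This integral is thus positive almost surely, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-grow}]
We drop the subscript $\eps$ from $u$, $M$ and $\mu$. Let $\mathcal E$ be the event in the lemma. By \eqref{seed}, $\mathcal E$ is empty unless $\eps\leq4C_0\theta^2/\kappa$, so we assume this. Put
\[
d=t-t',\quad h=\theta^{1-2\delta},\quad b=\theta^{1+\delta},\quad\Lambda=\frac{\sigma(h)^2}{\theta^2},\quad\ell=\Lambda^{-3/4}.
\]
By \eqref{H2},
\begin{equation}\label{Lambda}
\Lambda\geq c_0^2\,\theta^{-2(1-\alpha)}=c_0^2\,\theta^{-24\delta}.
\end{equation}
In particular $\Lambda\geq1$ and $2\ell\leq d$ if $\theta_0$ is small.

\emph{Step 1: a bound on $u$.} Let $\rho$ be the first time $r$ at which $\mu(D_t\cap([0,r]\times\R))=4\theta^2$. Let $\bar M$ and $\bar\mu$ be the restrictions of $M$ and $\mu$ to $D_t\cap([0,\rho]\times\R)$, and set $\bar u(z)=\frac12\bar M(\Delta(z))$. The total mass of $\bar\mu$ is at most $4\theta^2$. By BDG and Lemma \ref{l-std}(a),
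\[
\|\bar u(z)-\bar u(z')\|_p\leq C_p\big(\theta\wedge|z-z'|^{1/2}\big)\leq C_p\,\theta^{1-\delta}|z-z'|^{\delta/2}.
\]
Also $\bar u=0$ at time $0$. By Kolmogorov's criterion, $\bar u$ has a continuous version with $E\sup_{D_t}|\bar u|\leq C\theta^{1-\delta}$. Hence
\begin{equation}\label{bad1}
P\big(\sup\nolimits_{D_t}|\bar u|>h\big)\leq C\theta^\delta.
\end{equation}
On $\mathcal E$ we have $\rho=\infty$, so $\bar u=u$ and $\bar\mu=\mu$ on $D_t$.

\emph{Step 2: martingales on thin strips.} For $z=(s,y)$ let $z^\pm=s\pm y$. For points of $\HH$, $z'\in\Delta(z)$ exactly when both of these coordinates are at most as large at $z'$ as at $z$. Let $I_j=[j\ell,(j+1)\ell)$, where $j$ ranges over the integers for which $I_j$ meets $[-t',t']$. Define
\[
\phi_j(w)=\big(1-\operatorname{dist}(w,I_j)/\ell\big)_+,\qquad\chi(w)=\big(1-(w-t')_+/d\big)_+.
\]
These functions vanish for $w\geq t$, and $\sum_j\phi_j\leq3$. Consider the martingales
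\[
N_j^\pm(r)=\int_{[0,r]\times\R}\phi_j(z^\pm)\chi(z^\mp)\,\bar M(dz).
\]
Since $dz^+dz^-=2\,dz$, the stochastic Fubini theorem gives
\[
N_j^\pm(t)=4\int_{D_t}\phi_j'(z^\pm)\chi'(z^\mp)\,\bar u(z)\,dz.
\]
The supports of the $\phi_j'$ have bounded overlap, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{cs}
\sum_{\pm,j}N_j^\pm(t)^2\leq\frac C{\ell d}\int_{D_t}\bar u^2\,dz.
\end{equation}

Call $(\pm,j)$ \emph{heavy} if $\sup_r|N_j^\pm(r)|\geq b$, and \emph{light} otherwise. We have $\sum_{\pm,j}\langle N_j^\pm\rangle_t\leq24\theta^2$. By Doob's inequality, the expected number of heavy indices is at most $24\theta^{-2\delta}$. Thus
\begin{equation}\label{bad2}
P\big(\text{more than $\theta^{-3\delta}$ indices are heavy}\big)\leq24\theta^\delta.
\end{equation}

Let $\varphi(w)=w^2$ for $|w|\leq b$, and $\varphi(w)=2b|w|-b^2$ otherwise. Then $\varphi(w)\leq w^2$, $|\varphi'|\leq2b$, and $\varphi''=2\cdot\one_{(-b,b)}$ as a distribution. By the It\^o--Tanaka formula,
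\begin{equation}\label{tanaka}
\sum_{\pm,j}N_j^\pm(t)^2\geq\sum_{\text{light}}\langle N_j^\pm\rangle_t+V,\qquad V=\sum_{\pm,j}\int_0^t\varphi'(N_j^\pm)\,dN_j^\pm.
\end{equation}
Here $V$ is an integral against $\bar M$ whose integrand is bounded by $12b$. So $EV^2\leq Cb^2\theta^2$, and
\begin{equation}\label{bad3}
P(|V|>\theta^2/4)\leq C\theta^{2\delta}.
\end{equation}

\emph{Step 3: conclusion.} Suppose that $\mathcal E$ occurs and that none of the events in \eqref{bad1}, \eqref{bad2} and \eqref{bad3} does. We derive a contradiction when $\theta_0$ is small.

Each $z\in D_{t'}$ lies in one strip $\{z^+\in I_j\}$ and one strip $\{z^-\in I_{j'}\}$. The points for which both strips are heavy have total area at most $\ell^2\theta^{-6\delta}$. The density of $\mu$ on $D_t$ is at most $C_0(\eps+\sigma(h)^2)\leq C\Lambda\theta^2$. By \eqref{Lambda}, these points have $\mu$-measure at most
\[
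C\Lambda^{-1/2}\theta^{2-6\delta}\leq C\theta^{2+6\delta}\leq\theta^2/2.
\]
Every other point of $D_{t'}$ lies in a light strip, where the corresponding integrand $\phi_j\chi$ equals $1$. Hence $\sum_{\text{light}}\langle N_j^\pm\rangle_t\geq\theta^2/2$. Now \eqref{tanaka} and \eqref{cs} give
\[
\int_{D_t}u^2\,dz\geq c\,\ell d\,\theta^2.
\]
Since $\sigma$ is subadditive and nondecreasing on $[0,\infty)$, we have $\sigma(h)\leq2h\sigma(w)/|w|$ for $0<|w|\leq h$. Using \eqref{approx} and the fact that $u=0$ on $Z$, we get
\[
\mu(D_t)\geq\frac{\sigma(h)^2}{4C_0h^2}\int_{D_t}u^2\,dz\geq c\,\Lambda^{1/4}\theta^{2+5\delta}\geq c\,\theta^{2-\delta}.
\]
For small $\theta_0$ this exceeds $4\theta^2$, which contradicts the definition of $\mathcal E$.
\end{proof}

\section{Proof of Theorem \ref{t4}}\label{sec4}

We first define the dual process and state two lemmas. We then prove the theorem, and finally the lemmas. In this section $\|\cdot\|$ is the norm of $L^2(\R)$.

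For a finite real combination of point masses $m=\sum_jc_j\delta_{(t_j,x_j)}$ on $\R^2$, write $\langle m,f\rangle=\sum_jc_jf(t_j,x_j)$ and
\[
\psi^m(s,y)=\frac12\sum_jc_j\one_{\{|y-x_j|<t_j-s\}},\qquad(s,y)\in\R^2.
\]
Let $\nu_n$ be the restriction of $\nu$ to $\{|\xi|>1/n\}$. It is a finite measure, which is nonzero for large $n$. Put $\gamma_n=\int_{|\xi|\leq1/n}\xi^2\,\nu(d\xi)$. Then $\gamma_n\to0$, and by \eqref{H1},
\begin{equation}\label{trunc}
0\leq\sigma(w)^2-\int(1-e^{i\xi w})\,\nu_n(d\xi)\leq\gamma_nw^2.
\end{equation}

Fix $m$ with atoms in $[0,T]\times\R$. The dual process $(m_r)_{r\leq T}$ starts from $m_T=m$ and runs \emph{backward} in time. Write
\[
\psi_r=\psi^{m_r}(r,\cdot),\qquad A_r=\frac12\int_r^T\|\psi_s\|^2ds.
\]
At time $r$, the process gains an atom $\xi\delta_{(r,y)}$ at rate
\begin{equation}\label{rate}
\tfrac12\psi_r(y)^2\,dy\,\nu_n(d\xi).
\end{equation}
Explicitly, take independent exponential variables $e_1,e_2,\dots$ of rate $\nu_n(\R)$. The $j$th jump occurs when $A_r$ reaches $e_1+\dots+e_j$, and $(y,\xi)$ is then chosen with law proportional to \eqref{rate}. If the jumps accumulate at a finite time $\zeta$, then $A_r\to\infty$ as $r\downarrow\zeta$. In this case of blowup we set $A_r=\infty$ for $r\leq\zeta$, and every expression containing a factor $e^{-\lambda A_r}$, $\lambda>0$, is then taken to be $0$. New atoms are created inside the backward cones of the old ones. So every $\psi^{m_r}$ is supported in the union of the backward cones of the atoms of $m$.

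The dual depends only on $m$ and $\nu_n$. We write $\tilde E$ for its expectation, and for $\lambda>0$ we define
\[
\Phi_{\lambda,n}(m,F)=\tilde E\big[e^{-\lambda A_0}e^{i\langle m_0,F\rangle}\big],\qquad k_\lambda(r)=\frac\lambda2\|\psi_r\|^2e^{-\lambda A_r}.
\]
Note that $\int_{-\infty}^Tk_\lambda(r)\,dr\leq1$.

Given a weak solution $u$, a time $r\geq0$, and a combination $m'$ of point masses in $\HH$, let
\[
X_r(m')=\langle m',F\rangle+\int_{[0,r]\times\R}\psi^{m'}\,dM,\qquad\Theta(r,m')=Ee^{iX_r(m')}.
\]

\begin{lemma}\label{l-dual}
Let $0\leq\eps\leq1$, and let $u$ be a weak solution with coefficient $(\eps+\sigma^2)^{1/2}$. For every $\lambda>0$,
\[
\big|Ee^{i\langle m,u\rangle}-\Phi_{\lambda,n}(m,F)\big|\leq\Big|1-\frac\eps\lambda\Big|\,\tilde E\int_0^Tk_\lambda(r)|\Theta(r,m_r)|\,dr+\frac{C\gamma_n}\lambda,
\]
where $C$ is the supremum of $Eu(z)^2$ over the cones of the atoms of $m$.
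\end{lemma}

As $\lambda\to0$, the weight $k_\lambda$ concentrates on times when $\|\psi_r\|$ is large. The next lemma shows that $\Theta$ is small at these times, after averaging over translations. For $v=(v_0,v_1)\in[0,1]^2$, a superscript $v$ denotes translation of all atoms by $v$.

\begin{lemma}\label{l-rl}
Let $u$ be a nonvanishing solution of \eqref{swe}, and let $\eta>0$. There is $N<\infty$, independent of $n$ and of the dual path, with the following property. If $r\in[-1,T]$, $A_r<\infty$ and $\|\psi_r\|\geq N$, then
\[
\int_{[0,1]^2}\one_{\{r+v_0\geq0\}}\,|\Theta(r+v_0,m_r^v)|\,dv\leq\eta.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t4}]
For $\eps>0$, let $u_\eps$ be a weak solution with coefficient $(\eps+\sigma^2)^{1/2}$. Lemma \ref{l-dual} with $\lambda=\eps$ shows that
\[
Ee^{i\langle m,u_\eps\rangle}=\lim_{n\to\infty}\Phi_{\eps,n}(m,F)=:\Phi_\eps(m,F).
\]
So $u_\eps$ is unique in law. By Lemma \ref{l-std}(b), $\Phi_\eps(m,F)$ is then continuous in $F$. For $\eps'<\eps$ we have $e^{-\eps'A_0}\geq e^{-\eps A_0}$, and hence
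\[
|\Phi_{\eps'}(m,F)-\Phi_\eps(m,F)|\leq\Phi_{\eps'}(m,0)-\Phi_\eps(m,0).
\]
The numbers $\Phi_\eps(m,0)\in[0,1]$ increase as $\eps\downarrow0$. Therefore $\Phi_\eps(m,F)$ converges uniformly in $F$ to a limit $\Phi(m,F)$, which is continuous in $F$. By Lemma \ref{l-std}(b), $u_\eps$ converges in law to a weak solution $u^*$ of \eqref{swe}, and
\[
Ee^{i\langle m,u^*\rangle}=\Phi(m,F).
\]
Together with tightness, this shows that the law of $u^*$ is continuous in the data. By Proposition \ref{p-limit} with $Z=\emptyset$, $u^*$ is nonvanishing.

Now let $u$ be any nonvanishing solution of \eqref{swe}. The rates \eqref{rate} are translation invariant, so the dual started from $m^v$ may be taken to equal $m_r^v$ at time $r+v_0$. Apply Lemma \ref{l-dual} to $m^v$ with $\eps=0$, and integrate over $v$. Use Lemma \ref{l-rl} when $\|\psi_r\|\geq N$, and use $|\Theta|\leq1$ and $k_\lambda(r)\leq\lambda N^2$ otherwise. We obtain
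\[
\int_{[0,1]^2}\big|Ee^{i\langle m^v,u\rangle}-\Phi_{\lambda,n}(m^v,F)\big|\,dv\leq\eta+\lambda N^2(T+1)+\frac{C\gamma_n}\lambda.
\]
Let $n\to\infty$, then $\lambda\to0$, and then $\eta\to0$. This gives
\[
Ee^{i\langle m^v,u\rangle}=Ee^{i\langle m^v,u^*\rangle}\qquad\text{for a.e. }v\in[0,1]^2.
\]
Both sides are continuous in $v$, so they agree at $v=0$. Since $m$ is arbitrary, $u$ and $u^*$ have the same law.

Finally, for any nondegenerate approximation, the corresponding solutions are tight by Lemma \ref{l-std}. Their limit points are nonvanishing solutions by Proposition \ref{p-limit}. So they converge in law to $u^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-dual}]
By It\^o's formula, for fixed $m'$ the function $r\mapsto\Theta(r,m')$ is absolutely continuous, and
\[
\partial_r\Theta(r,m')=-\frac12\int\psi^{m'}(r,y)^2\,E\Big[\big(\eps+\sigma(u(r,y))^2\big)e^{iX_r(m')}\Big]dy.
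\]
By \eqref{mild},
\[
X_r(m')+\xi u(r,y)=X_r(m'+\xi\delta_{(r,y)}).
\]
So \eqref{trunc} gives, for every state $m'$ that the dual can reach,
\begin{align*}
\partial_r\Theta(r,m')={}&\frac12\iint\psi^{m'}(r,y)^2\big[\Theta(r,m'+\xi\delta_{(r,y)})-\Theta(r,m')\big]\nu_n(d\xi)\,dy\\
&-\frac12\|\psi^{m'}(r,\cdot)\|^2\big(\eps\,\Theta(r,m')+\mathcal R(r,m')\big),
\end{align*}
where $|\mathcal R|\leq C\gamma_n$. The double integral is the generator of the dual applied to $\Theta(r,\cdot)$.

Let $\rho_j$ be the time of the $j$th jump, or $0$ if there are fewer than $j$ jumps in $(0,T]$. Dynkin's formula for the bounded process $e^{-\lambda A_r}\Theta(r,m_r)$, in backward time, gives
\begin{multline*}
\tilde E\big[e^{-\lambda A_{\rho_j}}\Theta(\rho_j,m_{\rho_j})\big]-\Theta(T,m)\\
=\frac1\lambda\,\tilde E\int_{\rho_j}^Tk_\lambda(r)\big[(\eps-\lambda)\Theta(r,m_r)+\mathcal R(r,m_r)\big]dr.
\end{multline*}
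On $\{\rho_j>0\}$ we have $A_{\rho_j}=e_1+\dots+e_j$, and this sum tends to infinity. Also $\Theta(0,m_0)=e^{i\langle m_0,F\rangle}$. So the first expectation converges to $\Phi_{\lambda,n}(m,F)$ as $j\to\infty$. Since $\Theta(T,m)=Ee^{i\langle m,u\rangle}$ and $\int k_\lambda\leq1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-rl}]
There is a rectangle $K=[0,T+1]\times[-L,L]$, depending only on $m$, outside which all the functions $\psi^{m_r^v}$ vanish on $\HH$. For $B>0$ and $0<h\leq1$, let
\begin{align*}
g_B(z)&=E\exp\big(-\tfrac12B\,\sigma(u(z))^2\big),\\
\omega(h)&=\sup\big\{\|\sigma(u(z))-\sigma(u(z'))\|_2:\ z,z'\in K,\ |z-z'|\leq h\big\}.
\end{align*}
Since $u$ is nonvanishing, $\int_Kg_B\,dz\to0$ as $B\to\infty$. By continuity and Lemma \ref{l-std}(a), $\omega(h)\to0$ as $h\to0$. Choose $B$, and then $h$, so that
\begin{equation}\label{choice}
h+\sqrt B\,\omega(h)+\int_Kg_B\,dz\leq\eta.
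\end{equation}

We first show that, for large $N$, the inequality $\|\psi_r\|\geq N$ implies
\begin{equation}\label{slab}
\int_{r-h}^r\|\psi^{m_r}(s,\cdot)\|^2ds\geq B.
\end{equation}
Let $f=\psi^{m_r}-\psi^m$. The atoms of $m_r-m$ lie at times at least $r$. So for $s\leq r$, $f(s,y)$ is the sum of a function of $y+s$ and a function of $y-s$. Hence, for $s\geq0$ and a.e.\ $y$,
\[
f(r,y)=f(r-s,y+s)+f(r-s,y-s)-f(r-2s,y).
\]
It follows that $\|f(r,\cdot)\|^2\leq8\|f(r-s,\cdot)\|^2+2\|f(r-2s,\cdot)\|^2$. Integrating over $0\leq s\leq h/2$ gives
\[
\int_{r-h}^r\|f(s,\cdot)\|^2ds\geq\frac h{18}\|f(r,\cdot)\|^2.
\]
Since $\|\psi^m(s,\cdot)\|$ is bounded for $s\geq-2$, \eqref{slab} holds with $N$ depending only on $m$, $B$ and $h$.

Now fix $r$ and $m_r$ satisfying \eqref{slab}, and choose $r'\in[r-h,r)$ such that $\int_{r'}^r\|\psi^{m_r}(s,\cdot)\|^2ds=B$. Define a probability measure on $\R$ by
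\[
\pi(dy)=\frac1B\Big(\int_{r'}^r\psi^{m_r}(s,y)^2ds\Big)dy.
\]
Neither $r'$ nor $\pi$ depends on $v$. Suppose that $r+v_0\geq h$. Then
\[
X_{r+v_0}(m_r^v)-X_{r'+v_0}(m_r^v)=\int_{r'+v_0}^{r+v_0}\!\int\psi^{m_r^v}(s,y)\,\sigma(u(s,y))\,W(ds\,dy).
\]
Replacing $u(s,y)$ by $u(r'+v_0,y)$ changes this integral by at most $\sqrt B\,\omega(h)$ in $L^2(P)$. Conditionally on $\mathcal F_{r'+v_0}$, the new integral is centered Gaussian with variance
\[
B\int\sigma\big(u(r'+v_0,y+v_1)\big)^2\pi(dy).
\]
Conditioning on $\mathcal F_{r'+v_0}$ and applying Jensen's inequality to $\pi$, we get
\[
|\Theta(r+v_0,m_r^v)|\leq\sqrt B\,\omega(h)+\int(\one_Kg_B)(r'+v_0,y+v_1)\,\pi(dy).
\]
The integral of the last term over $v$ is at most $\int_Kg_B\,dz$. The set of $v\in[0,1]^2$ with $0\leq r+v_0<h$ has area at most $h$. So the lemma follows from \eqref{choice}.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t5}}\label{sec5}

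\begin{proof}[Proof of Theorem \ref{t1}]
Existence is Lemma \ref{l-std}(c). By the formula for $F$, it vanishes on a cone $\Delta(t,x)$ with $t>0$ if and only if $u_0=u_1=0$ on $[x-t,x+t]$.

If the data vanish on no interval, then every admissible set lies in the line $t=0$. By Theorem \ref{t2}, every weak solution is nonvanishing. By Theorem \ref{t4}, its law is unique.

If the data vanish on $[x-t,x+t]$ with $t>0$, then each cone $\Delta(s,x)$ with $0<s\leq t$ is admissible. Theorem \ref{t3} gives a continuum of weak solutions with mutually singular laws.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
Let $u^{(R)}(z)=R^{-\beta}u(Rz)$. Since $1+\alpha\beta=\beta$, this field is a nonvanishing solution of \eqref{mild} for the white noise $S\mapsto R^{-1}W(RS)$. Its data are $R^{-\beta}u_0(Rx)$ and $R^{1-\beta}u_1(Rx)$, which tend to $0$ uniformly because $\beta>1$. By Theorem \ref{t4}, $u^{(R)}$ converges in law to $U$.

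Since $t^{-\beta}u(t,x)=u^{(t)}(1,x/t)$, the moments converge to finite limits by Lemma \ref{l-std}(a). By uniqueness, the law of $U$ is invariant under the above scaling and under translations in $x$. So $P(U(t,x)=0)$ is the same for all $t>0$ and all $x$. As $U$ is nonvanishing, this probability is $0$, and therefore $E|U(1,0)|^p>0$.
\end{proof}

\end{document}
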